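\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Fl}{\mathbf{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\p}{\partial}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\intpart}[1]{\lfloor #1\rfloor}
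\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Minimizing movements in arbitrary codimension]{Minimizing movements for mean curvature flow in arbitrary codimension: existence and consistency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{generalized minimizing movements, higher codimension, flat chains mod 2, barriers, Brakke flow}
\subjclass[2020]{53E10, 49Q15, 49Q20, 35A15}

\begin{abstract}
In this paper we extend the Almgren-Taylor-Wang scheme to cycles mod $2$ of any dimension and codimension in $\R^n.$ We prove that its generalized minimizing movements exist for all times, agree with the classical mean curvature flow while that flow is smooth and embedded, and are carried by integral Brakke flows past singularities.
\end{abstract}

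\maketitle

\section{Introduction}

Many objects driven by surface or line tension do not bound a region. Vortex filaments in $\R^3$ and Lagrangian submanifolds of $\mathbb C^m$ are typical examples, and the basic evolution law for them is the mean curvature flow of an $m$-dimensional submanifold of $\R^n$ with $m\le n-2.$ Weak solutions of this flow are provided by Brakke's construction \cite{Brakke}, elliptic regularization \cite{Ilmanen,White09} and the level set method \cite{AS}. In codimension two the flow is also approximated by the Ginzburg-Landau equation \cite{BOS} and, in the smooth regime, by thresholding \cite{LY}.

Here we study the implicit time discretization of Almgren-Taylor-Wang \cite{ATW} and Luckhaus-Sturzenhecker \cite{LS}, which is the model case of De Giorgi's minimizing movements \cite{DG}. For boundaries of sets its consistency with the smooth flow was shown in \cite{ATW}, and Kholmatov \cite{Kh} proved consistency for the droplet scheme of \cite{BKh}; see \cite{Chambolle,EJ} for the relation with level set solutions. Recently De Gennaro and Stuvard \cite{DGS} showed that for hypersurfaces in $\R^n,$ $n\le7,$ the limits of the scheme are Brakke flows. All these proofs use the enclosed region, through the signed distance, the union and intersection of competitors, or a calibration. For currents of higher codimension a mass reducing flow, based on penalizing the flat distance, was constructed in \cite{Cheng}. To our knowledge, it has remained open whether the Almgren-Taylor-Wang scheme has an extension to higher codimension which converges to mean curvature flow. We answer this question affirmatively for all $1\le m<n.$

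Let $\cI_k$ be the group of compactly supported $k$-dimensional flat chains mod $2$ in $\R^n$ with finite mass and finite boundary mass, and let $\cZ_m:=\{S\in\cI_m:\ \p S=0\}.$ We write $\M$ for the mass, $\|\cdot\|$ for the mass measure and $\Fl$ for the flat norm. Every closed embedded $m$-dimensional submanifold, orientable or not, belongs to $\cZ_m.$ Given $0\neq S\in\cZ_m$ and $\tau>0,$ we set
\begin{equation}\label{functional}
\cF(Q;S,\tau):=\M(S+\p Q)+\frac1\tau\int \d_S\,d\|Q\|,\qquad Q\in\cI_{m+1},
\end{equation}
where $\d_S:=\dist(\cdot,\spt S).$ Thus $Q$ is the surface swept out in one time step and $S+\p Q$ is the new cycle. If $m=n-1,$ $S=\p E_0$ and $Q=E\Delta E_0,$ then \eqref{functional} is exactly the functional of \cite{ATW,LS}. We call $S\in\cZ_m$ \emph{admissible} if $\spt S$ has upper Minkowski dimension less than $m+1.$

\begin{definition}[\textbf{Generalized minimizing movement}]
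Let $T_0\in\cZ_m$ be admissible.
\begin{itemize}
\item[(a)] A (discrete) \emph{flat flow} with time step $\tau$ is a sequence $\{T(\tau,k)\}_{k\ge0}$ such that $T(\tau,0)=T_0$ and $T(\tau,k)=T(\tau,k-1)+\p Q_k,$ where $Q_k$ minimizes $\cF(\cdot;T(\tau,k-1),\tau).$ If $T(\tau,k-1)=0,$ we take $Q_k=0.$
\item[(b)] We write $T(\cdot)\in GMM(\cF,T_0)$ if $T:[0,+\infty)\to\cZ_m$ and, for some flat flows with $\tau_j\to0^+,$ we have $T(\tau_j,\intpart{t/\tau_j})\to T(t)$ in the flat norm for all $t\ge0.$
\end{itemize}
\end{definition}

Flat flows exist, and $GMM(\cF,T_0)$ is a nonempty set of $1/2$-H\"older curves (Theorem \ref{teo:existence}). Our first main result identifies it for smooth data.

\begin{theorem}[\textbf{Consistency in arbitrary codimension}]\label{teo:consistency}
Let $1\le m<n,$ let $\{\Gamma(t)\}_{t\in[0,t^\dag)}$ be a $C^\infty$ mean curvature flow of closed embedded $m$-dimensional submanifolds of $\R^n,$ and let $T_0:=\Gamma(0).$ Then every $T(\cdot)\in GMM(\cF,T_0)$ satisfies
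$$
T(t)=\Gamma(t)\quad\text{for all $t\in[0,t^\dag).$}
$$
Moreover, for any choice of the flat flows, as $\tau\to0^+,$
\begin{itemize}
\item[\rm(a)] $\spt T(\tau,\intpart{t/\tau})\to\Gamma(t)$ in the Hausdorff distance, locally uniformly in $t\in[0,t^\dag);$
\item[\rm(b)] $\|T(\tau,\intpart{t/\tau})\|\rightharpoonup\cH^m\res\Gamma(t)$ for every $t\in[0,t^\dag).$
\end{itemize}
\end{theorem}

The second result describes the limit at all times. No convergence of the masses is assumed.

\begin{theorem}[\textbf{GMM and Brakke flows}]\label{teo:brakke}
Let $T_0\in\cZ_m$ be admissible and let $T(\cdot)\in GMM(\cF,T_0)$ be the limit of the flat flows $T(\tau_j,\cdot).$ Then, along a subsequence, $\|T(\tau_j,\intpart{t/\tau_j})\|\rightharpoonup\mu_t$ for all $t\ge0,$ where $\mu_0=\|T_0\|$ and $\mu_t\ge\|T(t)\|.$ Furthermore:
\begin{itemize}
\item[\rm(a)] for a.e. $t,$ $\mu_t$ is the weight of an integral varifold $V_t$ with generalized mean curvature $H(\cdot,t),$ and $T(t)$ is the set where $V_t$ has odd multiplicity;
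\item[\rm(b)] $H\in L^2(d\mu_tdt),$ and for all $0\le t_1\le t_2$ and $0\le\phi\in C_c^1(\R^n\times[0,+\infty))$
\begin{equation}\label{brakke}
\int\phi(\cdot,t)\,d\mu_t\Big|_{t=t_1}^{t=t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\p_t\phi+\nabla\phi\cdot H-\phi|H|^2\big)\,d\mu_tdt.
\end{equation}
\end{itemize}
\end{theorem}

Our proof of Theorem \ref{teo:consistency} follows the plan of \cite{Kh}, which originates in \cite{ATW}. One perturbs the smooth flow into strict barriers depending on a small parameter $s,$ shows that they trap the flat flows when $\tau$ is small, and lets first $\tau\to0^+$ and then $s\to0^+.$ Our outer barriers are the tubes of radius $se^{\lambda t}$ around $\Gamma(t),$ as in \cite{AS}. There are no inner barriers; the constancy theorem and the continuity of $T(\cdot)$ take their place.

The main difficulty is the trapping. In \cite{ATW,Kh} it follows by evaluating the Euler-Lagrange equation at a contact point. In higher codimension a contact point can be singular, and even at a regular one the equation involves the unknown conormal of $Q.$ We show instead that, up to a chain of negligible mass, one step of the scheme is an almost normal displacement with small Lipschitz constant (Proposition \ref{prop:structure}). Interpolating between this displacement and a smooth one across the level sets of a test function, we obtain an integral form of the comparison (Proposition \ref{prop:onestep}). It implies that little mass crosses a barrier, and a comparison with balls (Theorem \ref{teo:balls}) then shows that none does. The same integral inequality gives Theorem \ref{teo:brakke}. For hypersurfaces an inequality of this form, and its use in deriving \eqref{brakke}, are due to \cite{DGS}; see also \cite{LO} for thresholding. The proof in \cite{DGS} rests on a pointwise curvature bound and on a calibration, and we have neither.

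Coefficients mod $2$ are used in an essential way: they force multiplicity one and yield universal upper density bounds, as discovered by Morgan \cite{Morgan}. We make no claim about the analogous scheme with integer coefficients.

Section \ref{sec:prelim} contains the construction of the barriers, the existence of GMM, the structure of minimizers and the two comparison theorems. Theorems \ref{teo:brakke} and \ref{teo:consistency} are proved in Sections \ref{sec:brakke} and \ref{sec:consistency}.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Notation}
The letters $c,C$ denote positive constants which depend only on $n,$ unless we say otherwise. We write $B_r(x)$ for an open ball, $N_r(A)$ for the closed $r$-neighborhood of $A,$ $\omega_m$ for the volume of the unit $m$-ball, and $\mu(\phi):=\int\phi\,d\mu.$ A \emph{$\rho$-net} of a set is a maximal $\rho$-separated subset. The balls of radius $\rho$ centered at the net cover the set, and those of radius $C\rho$ have bounded overlap.

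A $k$-chain mod $2$ of finite mass is identified with a $k$-rectifiable set $A,$ up to $\cH^k$-null sets. Addition is the symmetric difference, $\|A\|=\cH^k\res A,$ and $\Fl(A)=\inf\{\M(Z)+\M(Y):A=Z+\p Y\}.$ The symbols $\nabla^A,$ $\dv_A$ and $J_A$ stand for the tangential gradient, divergence and Jacobian. We use the following facts from \cite{Fleming}, \cite[4.2.26]{Federer} and \cite{White99}.

\begin{itemize}
\item[(F1)] A sequence in $\cI_k$ with equibounded supports, masses and boundary masses subconverges in the flat norm to an element of $\cI_k.$ For continuous $\phi\ge0,$ $A\mapsto\|A\|(\phi)$ is lower semicontinuous.

\item[(F2)] If $A\in\cI_k$ and $\phi$ is locally Lipschitz, then for a.e. $s$ we have $A\res\{\phi>s\}\in\cI_k$ and
$\p(A\res\{\phi>s\})=(\p A)\res\{\phi>s\}+\langle A,\phi,s\rangle.$ The slice is supported in $\spt A\cap\{\phi=s\},$ and $\int_a^b\M\langle A,\phi,s\rangle\,ds\le\int_{\{a<\phi<b\}}|\nabla^A\phi|\,d\|A\|.$

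\item[(F3)] If $f$ is Lipschitz, $f_\#A$ is the set of points with an odd number of preimages in $A.$ One has $\p f_\#A=f_\#\p A$ and $\|f_\#A\|(\phi)\le\int(\phi\circ f)J_Af\,d\|A\|$ for $\phi\ge0.$

\item[(F4)] Let $Z=\p A$ with $A\in\cI_k,$ and let $\ell>0.$ Then $Z=Z'+\p Y,$ where $Z'$ is a sum of $(k-1)$-faces of a cubical grid of side $\ell,$ $\spt Z'\subset N_{C\ell}(\spt Z)$ and $\M(Y)\le C\ell\,\M(Z).$ If $k\ge2,$ then $Z$ bounds a chain of mass at most $C\M(Z)^{k/(k-1)}.$

\item[(F5)] Let $\Sigma$ be a connected $k$-dimensional $C^1$-manifold, properly embedded in an open set $U.$ If $A\in\cI_k,$ $U\cap\spt A\subset\Sigma$ and $U\cap\spt\p A=\emptyset,$ then $A\res U$ is $0$ or $\Sigma.$
\end{itemize}

For $S\in\cZ_m$ and a Lipschitz map $u:\R^n\to\R^n,$ let $R(S,u)\in\cI_{m+1}$ be the image of $[0,1]\times S$ under $(t,x)\mapsto x+tu(x).$ Since $\d_S(x+tu(x))\le t|u(x)|$ on $\spt S,$ (F3) gives
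\begin{equation}\label{ruled}
\p R(S,u)=S+(\id+u)_\#S,\qquad \int\d_S\,d\|R(S,u)\|\le\int\!\!\int_0^1t|u|^2J_S(\id+tu)\,dt\,d\|S\|.
\end{equation}

We regard $m$-chains also as integral varifolds of multiplicity one. The mean curvature $H_V$ of an integral $m$-varifold $V$ with weight $\mu$ is defined by $\int\dv_VX\,d\mu=-\int H_V\cdot X\,d\mu$ for $X\in C_c^1.$ We recall the following results from \cite{Allard,Simon}.

\begin{itemize}
\item[(V1)] If $|H_V|\le\lambda,$ then $e^{\lambda r}r^{-m}\mu(B_r(x))$ is nondecreasing in $r,$ and it is at least $\omega_m$ when $x\in\spt\mu.$

\item[(V2)] Integral varifolds with equibounded mass and $\int|H|^2$ subconverge to an integral varifold, and $\int|H|^2$ is lower semicontinuous. If they are cycles mod $2$ in a fixed ball, they converge in the flat norm to the odd multiplicity part of the limit \cite[Theorem 3.3]{White09}.

\item[(V3)] If integral varifolds $V_j$ converge in a ball to a plane of multiplicity one and $\|H_{V_j}\|_\infty\to0,$ then in each smaller concentric ball $V_j$ is, for large $j,$ the multiplicity one graph of a function tending to $0$ in $C^1.$

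\item[(V4)] $\mu(\{\zeta\ge1\})\le C\mu(\zeta)^{1/m}\int(|\nabla\zeta|+\zeta|H_V|)\,d\mu$ for $0\le\zeta\in C_c^\infty(\R^n)$ \cite[7.1]{Allard}.
\end{itemize}

\subsection{Smooth mean curvature evolution of submanifolds}

We write $\tr_P$ for the trace over a plane $P.$

\begin{definition}[\textbf{Strict barriers}]
A family $G(t)=\{g(\cdot,t)<0\},$ where $g\in C^\infty(\R^n\times[0,t^*]),$ is a \emph{strict barrier} if at every zero of $g$
\begin{equation}\label{barrier}
\p_tg<\tr_P\nabla^2g\quad\text{for all $m$-planes $P$ orthogonal to $\nabla g.$}
\end{equation}
\end{definition}

The next computation is taken from \cite{AS}.

\begin{lemma}[\textbf{Tubes}]\label{lem:tubes}
Let $\Gamma(\cdot)$ be as in Theorem \ref{teo:consistency} and $t^*\in(0,t^\dag).$ There are $\lambda,s_0>0$ such that $G_s(t):=\{\dist(\cdot,\Gamma(t))<se^{\lambda t}\},$ $t\in[0,t^*],$ is a strict barrier for each $s\in(0,s_0).$
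\end{lemma}

\begin{proof}
Let $\kappa$ bound the second fundamental forms on $[0,t^*].$ Choose $r_0\le1/(2\kappa)$ so that $r(x,t):=\dist(x,\Gamma(t))$ is smooth in $\{0<r<r_0\}.$ There, write $x=y+r\nu$ with $y$ the nearest point of $\Gamma(t),$ and let $\kappa_1,\dots,\kappa_m$ be the principal curvatures at $y$ in the direction $\nu.$ Then $\p_tr=-H_{\Gamma(t)}(y)\cdot\nu=-\sum\kappa_i.$ The eigenvalues of $\nabla^2r$ on $\nu^\perp$ are the numbers $-\kappa_i/(1-r\kappa_i)\le 1/r,$ and $1/r$ with multiplicity $n-m-1.$ Hence, for $P\perp\nu,$
$$
\tr_P\nabla^2r\ge-\sum_{i=1}^m\frac{\kappa_i}{1-r\kappa_i}\ge\p_tr-2m\kappa^2r.
$$
Put $\lambda:=2m\kappa^2+1$ and $s_0:=r_0e^{-\lambda t^*}/2.$ Let $\xi$ be smooth and nondecreasing, equal to the identity on $[s/2,r_0/2],$ and constant on $[0,s/4]$ and on $[3r_0/4,+\infty).$ Then $g:=\xi(r)-se^{\lambda t}$ defines $G_s$ and satisfies \eqref{barrier}.
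\end{proof}

\subsection{GMM for mean curvature flow of cycles}

Whenever $Q$ minimizes $\cF(\cdot;S,\tau),$ we write
\begin{equation}\label{notation}
T:=S+\p Q,\qquad \d:=\d_S,\qquad D:=\int\d\,d\|Q\|,\qquad \cE:=\tau\M(S)+\M(S)-\M(T).
\end{equation}
Comparison with the zero chain gives $D/\tau\le\M(S)-\M(T),$ so that $\cE\ge\tau\M(S)+D/\tau.$ A cycle $T$ obtained in this way from an admissible $S$ is called \emph{$\tau$-regular}. These notions are invariant under the scaling $(x,\tau)\mapsto(x/\rho,\tau/\rho^2).$

\begin{theorem}[\textbf{Properties of minimizers}]\label{teo:minimizers}
There is $\Lambda=\Lambda(n)\ge1$ with the following properties. Let $S\ne0$ be admissible and $\tau>0.$ Then $\cF(\cdot;S,\tau)$ has a minimizer, and every minimizer $Q$ satisfies:
\begin{itemize}
\item[\rm(a)] $\spt Q$ lies in the convex hull of $\spt S,$ and $\M(Q)\le o(1)$ as $\tau\to0^+,$ where $o(1)$ depends only on $S$ and $\tau;$
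\item[\rm(b)] for every locally Lipschitz $\phi\ge0$
\begin{equation}\label{rough}
\|T\|(\phi)+\frac1\tau\int\phi\,\d\,d\|Q\|\le\|S\|(\phi)+\int|\nabla^Q\phi|\,d\|Q\|;
\end{equation}
\item[\rm(c)] $\d\le\Lambda\sqrt\tau$ on $\spt Q\cup\spt T,$ and $\|Q\|(B_r(y))\ge cr^{m+1}$ for $y\in\spt Q$ and $r\le\d(y)/2;$
\item[\rm(d)] $|H_T|\le\d/\tau\le\Lambda/\sqrt\tau,$ $\int\d^2\,d\|T\|\le2D,$ and
\begin{equation}\label{almostmin}
\M(T)\le\M(T+\p Y)+\tfrac{\Lambda}{\sqrt\tau}\,\M(Y)
\end{equation}
for all $Y\in\cI_{m+1}$ supported in a ball $B_{\sqrt\tau}(x)$ with $x\in\spt T;$
\item[\rm(e)] $cr^m\le\|T\|(B_r(x))\le Cr^m$ for $x\in\spt T$ and $r\le\sqrt\tau;$ in particular, $T$ is admissible;
\item[\rm(f)] if $S$ is $\tau$-regular, then for every Borel set $A$ and every $r>0$
\begin{equation}\label{layer}
\|Q\|(A\cap\{\d\le r\})\le Cr\,\|S\|(N_{2r}(A)),\qquad \M(Q)\le Cr\,\M(S)+D/r.
\end{equation}
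\end{itemize}
\end{theorem}

Notice that even existence requires an argument, since the weight vanishes on $\spt S$ and $\cF$ does not control $\M(Q).$ We first prove a lemma, whose upper bound is a variant of the mass bound in \cite{Morgan}.

\begin{lemma}\label{lem:morgan}
Let $A\in\cI_k,$ $k\ge1,$ $a\ge0,$ $\mu(s):=\|A\|(B_s(y))$ and $Z_s:=\p(A\res B_s(y)).$ Suppose that for a.e. $s\in(0,r)$ we have $\M(Z_s)\le2(a+\mu'(s)),$ and $\mu(s)\le3\M(Y)$ for every $Y\in\cI_k$ supported in $\overline{B_s(y)}$ with $\p Y=Z_s.$ Then
$$
\mu(r/2)\le C(r^k+ar).
$$
If also $a=0,$ $k\ge2$ and $y\in\spt A,$ then $\mu(s)\ge cs^k$ for $s\le r.$
\end{lemma}

\begin{proof}
By scaling let $r=1.$ The restriction on $\spt Y$ can be dropped, since we may project onto the ball. Apply (F4) to $Z_s$ with $\ell\in(0,1].$ The cubical chain $Z'$ is a boundary, so it bounds a sum of $k$-faces of the grid lying in a cube of side $C.$ Each face occurs at most once, so this sum has mass at most $C\ell^{k-n}.$ Therefore
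$$
\mu(s)\le C_1\ell\,(a+\mu'(s))+C_1\ell^{-n}\quad\text{for all $\ell\in(0,1].$}
$$
If $\mu(s)\ge2C_1,$ the choice $\ell=(2C_1/\mu(s))^{1/n}$ gives $\mu^{1+1/n}\le C_2(a+\mu').$ Thus either $\mu(1/2)\le\max\{1,2C_1,2C_2a\},$ or $\mu^{1+1/n}\le2C_2\mu'$ a.e. in $(1/2,1).$ In the second case integration yields $\mu(1/2)^{-1/n}\ge1/(4nC_2).$ This proves the upper bound. The lower bound follows by integrating $\mu^{(k-1)/k}\le C\mu',$ which comes from the last assertion of (F4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:minimizers}]
For $\epsilon\in[0,1]$ let $\cF_\epsilon$ be the functional \eqref{functional} with the weight $w:=\d+\epsilon$ in place of $\d.$ The projection onto the convex hull of $\spt S$ is $1$-Lipschitz, fixes $S$ and strictly decreases $w$ outside the hull. Hence all minimizers of $\cF_\epsilon$ are supported in the hull, and for $\epsilon>0$ a minimizer exists by (F1).
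\smallskip

{\it Step 1: local estimates.} Let $Q$ minimize $\cF_\epsilon$ and $T:=S+\p Q.$ The competitor $Q\res\{\phi\le s\}$ produces the cycle $T\res\{\phi\le s\}+S\res\{\phi>s\}+\langle Q,\phi,s\rangle.$ So for a.e. $s$
\begin{equation}\label{cut}
\|T\|(\{\phi>s\})+\frac1\tau\int_{\{\phi>s\}}w\,d\|Q\|\le\|S\|(\{\phi>s\})+\M\langle Q,\phi,s\rangle.
\end{equation}
Integrating over $s>0$ we get (b).

Let $0<r\le w(y)/2,$ so that $\max w\le3\min w$ on $\overline{B_r(y)}.$ Then Lemma \ref{lem:morgan} applies to $Q$ with $a=\|S\|(B_r(y)).$ Indeed, its first hypothesis follows from \eqref{cut} with $\phi=-|\cdot-y|,$ and the second from replacing $Q\res B_s(y)$ by $Y,$ which leaves $T$ unchanged. Thus
\begin{equation}\label{upperQ}
\|Q\|(B_{r/2}(y))\le Cr^{m+1}+Cr\|S\|(B_r(y)).
\end{equation}

{\it Step 2: existence and {\rm(a)}.} By admissibility there are $\alpha\in[m,m+1)$ and $C_S$ such that, for $\rho\le1,$ a $\rho/4$-net of $\{\rho<w\le2\rho\}\subset N_{2\rho}(\spt S)$ has at most $C_S\rho^{-\alpha}$ points. Using \eqref{upperQ} with $r=\rho/2$ at these points we find
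$$
\|Q\|(\{\rho<w\le2\rho\})\le CC_S\rho^{m+1-\alpha}+C\rho\,\M(S).
$$
We sum over dyadic $\rho,$ and use $\cH^{m+1}(\spt S)=0$ and $\int w\,d\|Q\|\le\tau\M(S).$ This gives
\begin{equation}\label{massQ}
\M(Q)\le C_S'r^{m+1-\alpha}+\tau\M(S)/r,\qquad r\in(0,1],
\end{equation}
uniformly in $\epsilon.$ By (F1), minimizers $Q_\epsilon$ subconverge to some $Q\in\cI_{m+1}$ as $\epsilon\to0^+.$ For each $Q'\in\cI_{m+1}$ we have $\cF_0(Q)\le\liminf\cF_\epsilon(Q_\epsilon)\le\lim\cF_\epsilon(Q')=\cF_0(Q'),$ so $Q$ is a minimizer. From now on $\epsilon=0.$ Taking $r=\sqrt\tau$ in \eqref{massQ} completes the proof of (a).
\smallskip

{\it Step 3: proof of {\rm(c)}.} Let $y\in\spt Q$ with $\rho:=\d(y)>0,$ and $\mu(s):=\|Q\|(B_s(y)).$ Since $\|S\|(B_\rho(y))=0,$ Lemma \ref{lem:morgan} gives $\mu(s)\ge cs^{m+1}$ for $s\le\rho/2$ and $\mu(\rho/4)\le C\rho^{m+1}.$ By \eqref{cut}, $\frac{\rho}{2\tau}\mu\le\mu'$ a.e. in $(0,\rho/2).$ Hence
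$$
C\rho^{m+1}\ge\mu(\rho/4)\ge e^{\rho^2/(16\tau)}\mu(\rho/8)\ge c\,e^{\rho^2/(16\tau)}\rho^{m+1},
$$
that is, $\rho\le C_0\sqrt\tau$ with $C_0=C_0(n).$ Since $\spt T\subset\spt S\cup\spt Q,$ (c) holds with $\Lambda:=C_0+1.$
\smallskip

{\it Step 4: proof of {\rm(d)} and {\rm(e)}.} Comparing $Q$ with $Q+Y$ we get $\M(T)\le\M(T+\p Y)+\frac1\tau\int\d\,d\|Y\|,$ which implies \eqref{almostmin}. With $Y=R(T,\pm\sigma X)$ and $\sigma\to0^+$ it also gives $|\int\dv_TX\,d\|T\||\le\frac1\tau\int\d\,|X|\,d\|T\|,$ so $|H_T|\le\d/\tau.$ The remaining claim in (d) follows from \eqref{rough} with $\phi=\d^2.$

The lower bound in (e) follows from (V1). For the upper bound let $x\in\spt T,$ $s\le\sqrt\tau/(2\Lambda)$ and $\mu(s):=\|T\|(B_s(x)).$ Let $Y$ be supported in $\overline{B_s(x)},$ with the same boundary as $T\res B_s(x).$ Testing \eqref{almostmin} with the cone from $x$ over $T\res B_s(x)+Y$ we obtain $\mu(s)\le\M(Y)+\frac12(\mu(s)+\M(Y)).$ So Lemma \ref{lem:morgan} applies with $a=0$ and proves the bound for $r\le\sqrt\tau/(4\Lambda).$ A covering extends it to $r\le\sqrt\tau.$
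\smallskip

{\it Step 5: proof of {\rm(f)}.} In the first inequality we may assume $r\le\Lambda\sqrt\tau,$ by (c). For $\rho=2^{-i}r,$ $i\ge1,$ take a $\rho/4$-net $\{y_l\}$ of $A\cap\{\rho<\d\le2\rho\}.$ The balls $B_{3\rho}(y_l)$ lie in $N_{2r}(A),$ and each has $\|S\|$-measure at least $c\rho^m,$ by (e) for $S.$ So the net has at most $C\rho^{-m}\|S\|(N_{2r}(A))$ points. By \eqref{upperQ}, $\|Q\|(B_{\rho/4}(y_l))\le C\rho^{m+1}.$ Summing over $l$ and $i$ we get the first inequality. The second follows because $\|Q\|(\{\d>r\})\le D/r.$
\end{proof}

From now on we abbreviate $T_k:=T(\tau,k)$ and $\mu_t^\tau:=\|T_{\intpart{t/\tau}}\|,$ and we denote by $K$ the convex hull of $\spt T_0.$

\begin{theorem}[\textbf{Existence of GMM}]\label{teo:existence}
Let $T_0$ be admissible. Then flat flows exist for all $\tau>0$ and are supported in $K.$ Any sequence of flat flows with $\tau_j\to0^+$ subconverges, locally uniformly in time, to an element of $GMM(\cF,T_0).$ Every $T(\cdot)\in GMM(\cF,T_0)$ satisfies
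$$
\Fl(T(t)-T(s))\le C\,\M(T_0)\,|t-s|^{1/2},\qquad s,t\ge0.
$$
\end{theorem}

\begin{proof}
Theorem \ref{teo:minimizers} can be iterated, and $T_k$ is $\tau$-regular for $k\ge1.$ Let $D_k$ and $\cE_k$ be the quantities \eqref{notation} of the $k$-th step. Then
\begin{equation}\label{sums}
\M(T_k)\le\M(T_0),\qquad\sum_{k\ge1}D_k\le\tau\M(T_0),\qquad\sum_{1\le k\le t/\tau}\cE_k\le(1+t)\M(T_0).
\end{equation}
For $k_1<k_2,$ the second inequality in \eqref{layer} with $r=\sqrt{\tau/(k_2-k_1)}$ yields
$$
\Fl(T_{k_2}-T_{k_1})\le\sum_{k_1<k\le k_2}\M(Q_k)\le\M(Q_1)+C\M(T_0)\sqrt{(k_2-k_1)\tau}.
$$
Since $\M(Q_1)\to0$ as $\tau\to0^+,$ we conclude by (F1) and the Arzel\`a-Ascoli argument.
\end{proof}

\subsection{Comparison of flat flows with balls}

The following discrete form of Brakke's clearing out lemma \cite[6.3]{Brakke} replaces the comparison with balls in \cite{ATW} and with Winterbottom shapes in \cite{Kh}.

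\begin{theorem}\label{teo:balls}
There is $\vartheta=\vartheta(n)>0$ with the following property. Let $\{T_k\}$ be a flat flow, $p\in\R^n,$ $\bar k\ge0$ and $\tau\le\vartheta r^2.$ Assume that
$$
\|T_k\|(B_r(p))\le\vartheta r^m\quad\text{for all $k\ge0$ with $0\le(\bar k-k)\tau\le r^2,$}
$$
and that either $\bar k\tau\ge2r^2$ or $B_r(p)\cap\spt T_0=\emptyset.$ Then $p\notin\spt T_{\bar k}.$
\end{theorem}

The proof uses two local energy estimates.

\begin{lemma}\label{lem:local}
Let $S$ be $\tau$-regular, $Q$ a minimizer of $\cF(\cdot;S,\tau),$ $B$ a ball and $B^+:=N_{2\Lambda\sqrt\tau}(B).$ If $\zeta\in C_c^1(B;[0,1])$ and $|\nabla\zeta|\le\kappa,$ then
\begin{gather}
\|T\|(\zeta^3)+\frac1{2\tau}\int\zeta^3\d\,d\|Q\|\le\|S\|(\zeta^3)+C\kappa^2\tau\|S\|(B^+),\label{local1}\\
\tau^2\int_B|H_T|^2\,d\|T\|\le4\int_{B^+}\d\,d\|Q\|.\label{local2}
\end{gather}
\end{lemma}

\begin{proof}
Let $r_0:=6\kappa\tau.$ Distinguishing the cases $\zeta\d\ge r_0$ and $\zeta\d<r_0$ we see that
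$$
|\nabla\zeta^3|\le\frac{\zeta^3\d}{2\tau}+3\kappa\min\{1,(r_0/\d)^2\}\quad\text{in $B.$}
$$
By Theorem \ref{teo:minimizers} (c) and (f), $\|Q\|(B\cap\{\d\le r\})\le Cr\|S\|(B^+)$ for all $r>0.$ Hence
$$
\int_B\min\{1,(r_0/\d)^2\}\,d\|Q\|\le\int_0^1\|Q\|(B\cap\{\d\le r_0/\sqrt s\})\,ds\le Cr_0\|S\|(B^+),
$$
and \eqref{local1} follows from \eqref{rough}. For \eqref{local2} use $|H_T|\le\d/\tau$ and \eqref{rough} with $\phi=(\d-\dist(\cdot,B))_+^2.$
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:balls}]
Let $p=0,$ and set $T_k:=T_0$ and $Q_k:=0$ for $k\le0.$ Define
$$
I_\rho:=\{k\in\Z:\ 0\le(\bar k-k)\tau\le\rho^2\},\qquad\Theta(\rho):=\rho^{-m}\max_{k\in I_\rho}\|T_k\|(B_\rho).
$$
We claim that
\begin{equation}\label{decay}
\Theta(\rho/8)\le C_1\Theta(\rho)^{1+1/m}\quad\text{if $100\Lambda\sqrt\tau\le\rho\le r.$}
\end{equation}
By scaling let $\rho=1,$ and write $\Theta:=\Theta(1).$ For balls $B\subset B_{3/4}$ the estimates \eqref{local1} and \eqref{local2} hold at every step $k\in I_1.$ For $k\ge2$ this is Lemma \ref{lem:local}. Indices $k\le1$ occur only when $B_1\cap\spt T_0=\emptyset,$ and then $T_k$ and $Q_k$ have no mass in $B_{3/4}$ by Theorem \ref{teo:minimizers} (c).

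Sum \eqref{local1} over $k\in I_{1/2},$ with $B=B_{3/4}$ and $\zeta=1$ on $B_{1/2}.$ Together with \eqref{local2} this gives
$$
\tau\sum_{k\in I_{1/2}}\int_{B_{1/3}}|H_{T_k}|^2\,d\|T_k\|\le C\Theta.
$$
Then by (V4)
$$
\tau\sum_{k\in I_{1/2}}\|T_k\|(B_{1/4})\le C\Theta^{1/m}\,\tau\sum_{k\in I_{1/2}}\int_{B_{1/3}}(1+|H_{T_k}|^2)\,d\|T_k\|\le C\Theta^{1+1/m}.
$$
In particular, $\|T_{k_0}\|(B_{1/4})\le C\Theta^{1+1/m}$ for some $k_0\in I_{1/2}\setminus I_{1/8}.$ Now sum \eqref{local1} from $k_0+1$ to any $k\in I_{1/8},$ with $B=B_{1/5}$ and $\zeta=1$ on $B_{1/8}.$ We obtain $\|T_k\|(B_{1/8})\le C\Theta^{1+1/m},$ which is \eqref{decay}.

Let $C_1\vartheta^{1/m}\le1$ and $\vartheta\le(100\Lambda)^{-2}.$ Iterating \eqref{decay} from $\rho=r$ we find $\rho\in[\sqrt\tau,100\Lambda\sqrt\tau]$ with $\Theta(\rho)\le\vartheta.$ If $p\in\spt T_{\bar k},$ then $\bar k\ge1,$ and Theorem \ref{teo:minimizers} (e) gives $\Theta(\rho)\ge c.$ This is impossible for small $\vartheta.$
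\end{proof}

\subsection{Structure of minimizers of $\cF$}

In this subsection we show that a minimizer can be traded for a ruled chain and a small remainder, at almost no cost.

\begin{proposition}\label{prop:structure}
For each $\delta\in(0,1)$ there is $\tau_\delta=\tau_\delta(n)>0$ with the following property. If $\tau<\tau_\delta,$ $S$ is $\tau$-regular and $Q$ minimizes $\cF(\cdot;S,\tau),$ then there are a Lipschitz map $u:\R^n\to\R^n$ and $W\in\cI_{m+1}$ such that
\begin{itemize}
\item[\rm(a)] $T=(\id+u)_\#S+\p W$ and $\M(W)\le\delta\cE;$
\item[\rm(b)] $\Lip u\le\delta,$ $|u|\le\sqrt\tau,$ and $\|S\|$-a.e. the component of $u$ tangent to $S$ has length at most $\delta|u|;$
\item[\rm(c)] $\frac12\int|u|^2\,d\|S\|+\int\d\,d\|W\|\le(1+\delta)D.$
\end{itemize}
\end{proposition}

We need two lemmas. Together they say that, below the scale $\sqrt\tau,$ both $S$ and $T$ are flat graphs near most points.

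\begin{lemma}\label{lem:density}
For each $\eta\in(0,1)$ there is $\sigma>0$ such that, if $S$ is $\tau$-regular and $\rho\le\sigma\sqrt\tau,$ then
$$
\Sigma(S,\rho):=\{x\in\spt S:\ \|S\|(B_\rho(x))>(1+\eta)\omega_m\rho^m\}
$$
has $\|S\|$-measure at most $\eta\M(S).$
\end{lemma}

\begin{proof}
By scaling let $\tau=1.$ A $1/4$-net of $\spt S$ has at most $C\M(S)$ points. It is therefore enough to show that $\|S_j\|(\Sigma(S_j,\rho_j)\cap B_{1/4})\to0$ along a subsequence, whenever $S_j$ are $1$-regular, $0\in\spt S_j$ and $\rho_j\to0.$

By Theorem \ref{teo:minimizers} (e), (F1) and (F2), we may assume that $\|S_j\|\rightharpoonup\mu$ in $B_1$ and that $S_j\res B_{s_j}\to A\in\cI_m$ for some $s_j\in(1/2,1).$ Write $S_j\res B_{s_j}=A+Z_j+\p Y_j$ with $\M(Z_j)+\M(Y_j)\to0.$ For $0\le\phi\in C_c^1(B_{1/2})$ and a.e. $s>0,$ testing \eqref{almostmin} with $Y_j\res\{\phi>s\}$ gives
$$
\|S_j\|(\{\phi>s\})\le\|A\|(\{\phi>s\})+\M(Z_j)+\M\langle Y_j,\phi,s\rangle+\Lambda\M(Y_j).
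$$
Integrating over $s\in(0,\max\phi)$ and letting $j\to\infty$ we get $\mu\le\|A\|$ in $B_{1/2}.$ Since $A$ has multiplicity one, the upper $m$-density of $\mu$ is at most $1$ at $\mu$-a.e. $x\in\overline{B_{1/4}}.$

For such $x$ there are small $r,r'>0$ with $e^{\Lambda r}\mu(\overline{B_{r+r'}(x)})<(1+\eta)\omega_mr^m.$ By (V1), $B_{r'}(x)$ does not meet $\Sigma(S_j,\rho_j)$ for large $j.$ Given $\epsilon>0,$ some finite union $O$ of these balls satisfies $\mu(\overline{B_{1/4}}\setminus O)<\epsilon.$ Hence
\[
\limsup_j\|S_j\|(\Sigma(S_j,\rho_j)\cap B_{1/4})\le\limsup_j\|S_j\|(\overline{B_{1/4}}\setminus O)<\epsilon.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:graphs}
For each $\epsilon\in(0,1)$ there is $\eta\in(0,\epsilon)$ with the following property. Let $S$ be $\tau$-regular, $Q$ a minimizer of $\cF(\cdot;S,\tau),$ $x\in\spt S$ and $\rho\le\eta\sqrt\tau.$ Assume that
\begin{equation}\label{good}
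\|S\|(B_\rho(x))\le(1+\eta)\omega_m\rho^m,\qquad\d\le\eta\rho\ \text{ on $B_\rho(x)\cap\spt Q.$}
\end{equation}
Then, in suitable orthonormal coordinates centered at $x,$ $S$ and $T$ coincide in $B_{\rho/4}(x)$ with the graphs of $\epsilon$-Lipschitz maps $f_S,f_T:\R^m\to\R^{n-m}$ such that $|f_S|,|f_T|\le\epsilon\rho.$
\end{lemma}

\begin{proof}
Take counterexamples with $\eta_j\to0,$ rescaled so that $x=0$ and $\rho=1.$ Then $|H_{S_j}|,|H_{T_j}|\le\Lambda\eta_j.$ The $S_j$ subconverge in $B_1$ to a stationary integral varifold of mass at most $\omega_m$ whose support contains $0.$ It is a cone of density one, hence a plane $P$ of multiplicity one. By \eqref{layer}, $\|Q_j\|(B_{1/2})\le C\eta_j.$ So by \eqref{rough} the $T_j$ subconverge in $B_{1/2}$ to a stationary integral varifold with weight at most $\cH^m\res P.$ By the constancy theorem \cite[41.1]{Simon} this limit is $P$ or $0.$

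Suppose that it is $0.$ Let $\pi$ be the orthogonal projection onto $P,$ and choose $s_j\in(1/4,1/3)$ such that the mass of the slice of $Q_j$ by $\p B_{s_j}$ tends to $0.$ The $(m+1)$-chain $\pi_\#(Q_j\res B_{s_j})$ vanishes. Taking its boundary we get $\M(\pi_\#(S_j\res B_{s_j}))\to0.$ This is impossible, because by (V3) $S_j\res B_{s_j}$ is a graph over a set containing $P\cap B_{1/5}.$ Thus both limits equal $P,$ and (V3) gives the assertion for large $j,$ a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:structure}]
Let $\theta\le1/10$ be the reciprocal of an integer. We prove the assertions with $C\theta$ in place of $\delta.$ Put $\epsilon:=\theta^3,$ let $\eta$ be given by Lemma \ref{lem:graphs}, and set
$$
\rho:=\tau^{3/4},\qquad\ell:=\frac{\rho}{100\sqrt n}.
$$
Throughout, $\tau$ is small in terms of $\theta$ and $n$ only.
\smallskip

{\it Step 1: good cubes.} Let $\Sigma$ be the set of $x\in\spt S$ at which \eqref{good} fails. If the second condition fails at $x,$ then Theorem \ref{teo:minimizers} (c) and (e) give
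$$
\int_{B_{2\rho}(x)}\d\,d\|Q\|\ge c(\eta\rho)^{m+2}\ge c\,\eta^{m+2}\rho^2\,\|S\|(B_\rho(x)).
$$
Summing over a $\rho$-net of such points, and using Lemma \ref{lem:density} for the first condition, we obtain
$$
\tau\|S\|(\Sigma)\le\eta\tau\M(S)+C\eta^{-m-2}\sqrt\tau\,\frac D\tau\le\eta\,\cE.
$$

Take a grid of closed cubes of side $\ell,$ and let $A_1$ be the closed $\theta\ell$-neighborhood of the union of their boundaries. By \eqref{layer} with $r=\tau,$ $\M(Q)\le C\cE.$ Averaging over translations, we can thus choose the grid so that $\|Q\|(A_1)\le C\theta\cE.$ Call a cube $q$ \emph{good} if the concentric cube of side $3\ell$ contains a point $x_q\in\spt S\setminus\Sigma,$ and let $A_2$ be the union of the other cubes. For $r:=\tau/\theta<\ell/2$ we have $\spt S\cap N_{2r}(A_2)\subset\Sigma.$ By \eqref{layer}, $\|Q\|(A_2)\le Cr\|S\|(\Sigma)+D/r.$ Hence
\begin{equation}\label{badmass}
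\|Q\|(A_1\cup A_2)\le C\theta\cE.
\end{equation}
For good $q$ put
$$
D_q:=\int_{B_{\rho/4}(x_q)}\d\,d\|Q\|+\int_{B_{\rho/4}(x_q)}\d^2\,d\|T\|.
$$
These balls have bounded overlap, so $\sum_qD_q\le CD$ by Theorem \ref{teo:minimizers} (d).
\smallskip

{\it Step 2: a cutoff in each good cube.} Fix a good cube $q.$ Let $z=(z',z'')\in\R^m\times\R^{n-m},$ $f_S$ and $f_T$ be given by Lemma \ref{lem:graphs} at $x_q.$ Balls are centered at $x_q,$ so that $q\subset\overline{B_{\rho/50}}.$ Set
$$
a(z):=|z''-f_S(z')|,\qquad h(z)=h(z'):=|f_T(z')-f_S(z')|.
$$
The points of $\spt S$ nearest to a point of $B_{\rho/8}$ lie in $B_{\rho/4}.$ Therefore
\begin{equation}\label{vertical}
\d\le a\le(1+\epsilon)\d\ \text{ in $B_{\rho/8},$}\qquad a\le2\epsilon\rho\ \text{ on $B_{\rho/8}\cap\spt Q.$}
\end{equation}
Since $h\le2\epsilon\rho$ and $\Lip h\le2\epsilon,$ we have $N_{2r}(q\cap\{h>r\})\subset B_{\rho/20}\cap\{h>r/2\}$ for $r>0.$ By \eqref{layer},
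$$
\int_q(h-\d)_+\,d\|Q\|=\int_0^\infty\|Q\|(q\cap\{\d\le r<h\})\,dr\le C\int_{B_{\rho/20}}h^2\,d\|S\|\le CD_q.
$$
The last inequality holds because $h(z')\le2\d(z',f_T(z'))$ for $|z'|<\rho/20,$ by \eqref{vertical}. Thus $\int_q(\d+h)\,d\|Q\|\le CD_q.$ Consequently there is $i\in\{0,\dots,1/\theta-1\}$ for which the function
$$
\chi_q:=\min\Big\{1,\Big(\frac{\dist(\cdot,\R^n\setminus q)}{\theta^2\ell}-i\Big)_+\Big\}
$$
satisfies
\begin{equation}\label{pigeon}
\int_{\{0<\chi_q<1\}}(\d+h)\,d\|Q\|\le C\theta D_q.
\end{equation}
Note that $\chi_q=1$ on $q\setminus A_1$ and $\epsilon\rho\Lip\chi_q\le C\theta.$
\smallskip

{\it Step 3: definition of $u$ and $W.$} In each good cube, using its coordinates, let
$$
u(z):=\chi_q(z)\,\big(0,f_T(z')-f_S(z')\big),\qquad\Pi(z):=z+\chi_q(z)\,\big(0,f_T(z')-z''\big).
$$
Elsewhere let $u:=0$ and $\Pi:=\id.$ Both maps are Lipschitz, $\Lip u\le C\theta$ and $|u|\le2\epsilon\rho.$ Since $u$ is vertical and $\Lip f_S\le\epsilon,$ assertion (b) follows. Moreover, $\Pi=\id$ on $\spt T$ and $\Pi=\id+u$ on $\spt S.$ Hence $W:=\Pi_\#Q$ satisfies $\p W=T+(\id+u)_\#S.$

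Let $\chi:=\sum_q\chi_q.$ We have $J_Q\Pi=1$ a.e. on $\{\chi=0\}.$ We have $J_Q\Pi=0$ a.e. on $\{\chi=1\},$ since this set is mapped into $m$-dimensional graphs. On $\spt Q\cap\{0<\chi_q<1\},$ \eqref{vertical} gives $|f_T(z')-z''|\le a+h\le4\epsilon\rho.$ So on this set $J_Q\Pi\le C$ and $\d\circ\Pi\le3\d+h.$ From \eqref{badmass} and \eqref{pigeon} we deduce
\begin{equation}\label{West}
\M(W)\le C\theta\cE,\qquad\int\d\,d\|W\|\le\int_{\{\chi=0\}}\d\,d\|Q\|+C\theta D.
\end{equation}
This proves (a).
\smallskip

{\it Step 4: proof of {\rm(c)}.} Fix a good cube $q,$ and let $\Phi(z):=(z',a(z))\in\R^{m+1},$ so that $\Lip\Phi\le1+\epsilon.$ Choose $s\in(\rho/10,\rho/8)$ for which (F2) holds for $Q':=Q\res B_s.$ By \eqref{vertical}, the slice of $Q$ by $\p B_s$ lies in $\{|z'|>\rho/20\}.$ Therefore, in the cylinder $\{(y,t):|y|<\rho/20\},$ the boundary of $\Phi_\#Q'$ is the sum of the graphs of $0$ and $h.$ By (F5), the bounded set $\Phi_\#Q'$ coincides in this cylinder with $\{0<t<h(y)\}.$

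The function $\gamma(y):=\chi_q(y,f_S(y))^2$ vanishes for $|y|>\rho/50.$ On $\spt Q'$ we have $\gamma(z')\le\chi_q(z)+C\theta,$ by \eqref{vertical}. Hence (F3) gives
$$
\frac12\int\gamma h^2\,dy=\int_{\Phi_\#Q'}\gamma(y)\,t\,dy\,dt\le(1+C\epsilon)\int\gamma(z')\,a\,d\|Q'\|\le\int\chi_q\d\,d\|Q\|+C\theta D_q.
$$
Since $\int_q|u|^2\,d\|S\|\le(1+C\epsilon)\int\gamma h^2\,dy,$ summation over $q$ yields
$$
\frac12\int|u|^2\,d\|S\|\le\int_{\{\chi>0\}}\d\,d\|Q\|+C\theta D.
$$
Adding the second inequality in \eqref{West} we get (c).
\end{proof}

\subsection{Smooth barriers for flat flows}

The following theorem is the counterpart of \cite[Lemma 3.1]{Kh}. It holds for all admissible initial data, and singularities of the flow play no role in it.

\begin{theorem}[\textbf{Trapping}]\label{teo:trapping}
Let $T_0$ be admissible and let $\{G(t)\}_{t\in[0,t^*]}$ be a strict barrier with $\spt T_0\subset G(0).$ There is $\tau_0>0$ such that every flat flow starting from $T_0$ with $\tau<\tau_0$ satisfies
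$$
\spt T(\tau,k)\subset G(k\tau),\qquad0\le k\tau\le t^*.
$$
\end{theorem}

We first establish the integral inequality on which it rests. For $m=n-1\le6,$ compare \cite{DGS}.

\begin{proposition}\label{prop:onestep}
Let $S$ be $\tau$-regular and $Q$ a minimizer of $\cF(\cdot;S,\tau).$ Let $\phi:\R^n\to[0,+\infty)$ and $X:\R^n\to\R^n$ satisfy $\|\phi\|_{C^2},\|X\|_{C^1}\le L.$ Then
\begin{equation}\label{onestep}
\begin{aligned}
\|T\|(\phi)-\|S\|(\phi)\le{}&\tau\int\dv_T(\phi X-\nabla\phi)\,d\|T\|\\
&+\tau\int\big(\dv_S(\phi X)+\phi|X|^2\big)\,d\|S\|+o(1)\,\cE,
\end{aligned}
\end{equation}
where $o(1)$ depends only on $n,$ $L$ and $\tau,$ and vanishes as $\tau\to0^+.$
\end{proposition}

\begin{proof}
Here constants may also depend on $L,$ and $\tau$ is small. Choose $\delta=\delta(\tau)\ge\tau,$ tending to $0$ so slowly that $\tau<\tau_\delta.$ Let $u$ and $W$ be given by Proposition \ref{prop:structure}, and put $U:=\id+u.$ By assertion (c) there,
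\begin{gather}
\int(|u|^2+\tau^2)\,d\|S\|+\int\d\,d\|W\|\le C\tau\cE,\qquad\int|u|\,d\|S\|\le C\cE,\label{ubounds}\\
\M(T)+\frac1{2\tau}\int|u|^2\,d\|S\|+\frac1\tau\int\d\,d\|W\|\le\cF(Q';S,\tau)+\delta\cE\quad\text{for all $Q'\in\cI_{m+1}.$}\label{quasi}
\end{gather}

{\it Step 1: the discrete motion law.} We claim that
\begin{equation}\label{law}
\Big|\tau\int\dv_TX\,d\|T\|+\int u\cdot X\,d\|S\|\Big|\le C\sqrt\delta\,\cE.
\end{equation}
Let $\Psi:=\id+\tau X,$ $v:=\Psi\circ U-\id$ and $Q':=R(S,v)+\Psi_\#W.$ Then $S+\p Q'=\Psi_\#T,$ whose mass is at most $\M(T)+\tau\int\dv_TX\,d\|T\|+C\tau^2\M(T).$ Moreover, $\Lip v\le C\delta$ and $|v-u-\tau X|\le C\tau|u|.$ By \eqref{ruled} and \eqref{ubounds},
\begin{align*}
\int\d\,d\|Q'\|&\le(1+C\delta)\Big(\frac12\int|v|^2\,d\|S\|+\int(\d+L\tau)\,d\|W\|\Big)\\
&\le\frac12\int|u+\tau X|^2\,d\|S\|+\int\d\,d\|W\|+C\delta\tau\cE.
\end{align*}
Inserting these bounds in \eqref{quasi} we get
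$$
0\le\tau\int\dv_TX\,d\|T\|+\int u\cdot X\,d\|S\|+\frac\tau2\int|X|^2\,d\|S\|+C\delta\cE.
$$
Replacing $X$ by $\pm\sqrt\delta X$ and dividing by $\sqrt\delta$ gives \eqref{law}.
\smallskip

{\it Step 2: localized competitors.} Put $\psi:=\phi\circ U,$ $b:=\tau X-u$ and $\lambda:=\tau/\sqrt\delta\le\sqrt\tau.$ For $s\in(-\lambda,L)$ let
$$
u_s:=u+\min\{1,(\psi-s)_+/\lambda\}\,b,\qquad Q_s:=R(S,u_s)+W\res\{\phi\le s\}.
$$
Thus $u_s=u$ on $\{\psi\le s\}$ and $u_s=\tau X$ on $\{\psi\ge s+\lambda\}.$ In particular, $(U_\#S)\res\{\phi\le s\}=(\id+u_s)_\#(S\res\{\psi\le s\}).$ Since $\p W=T+U_\#S,$ for a.e. $s$
\begin{equation}\label{competitor}
S+\p Q_s=T\res\{\phi\le s\}+(\id+u_s)_\#(S\res\{\psi>s\})+\langle W,\phi,s\rangle.
\end{equation}

On $\Omega_s:=\{s<\psi<s+\lambda\}$ the tangential differential of $u_s$ is $A+B,$ where $|A|\le C\delta$ and $B=b\otimes\nabla^S\psi/\lambda$ has rank at most one. There, for $t\in[0,1],$
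\begin{equation}\label{jacobian}
J_S(\id+tu_s)\le C(1+|B|),\qquad J_S(\id+u_s)\le1+\frac{b\cdot\nabla^S\psi}{\lambda}+C(\delta+|B|^2).
\end{equation}
For the first bound, use an orthonormal basis of the tangent plane with $m-1$ vectors in $\ker B.$ The second follows from the first if $|B|\ge1.$ If $|B|\le1,$ it follows from $J\le(1+J^2)/2$ by expanding the polynomial $J^2.$

Since $1+|B|\le C\sqrt\tau/\lambda\le C\tau/\lambda^2,$ the set $\Omega_s$ contributes at most $C\tau\lambda^{-2}\int_{\Omega_s}(|u|^2+\tau^2)\,d\|S\|$ to the bound \eqref{ruled} for $R(S,u_s).$ Outside $\Omega_s$ we have $J_S(\id+tu_s)\le1+C\delta$ a.e. On $\{\psi\ge s+\lambda\}$ we also have $J_S(\id+u_s)\le1+\tau\dv_SX+C\tau^2$ a.e. Now take $Q'=Q_s$ in \eqref{quasi}, use \eqref{competitor} and \eqref{jacobian}, and cancel the common terms. The result is
\begin{align*}
\|T\|(\{\phi>s\})\le{}&\int_{\{\psi>s\}}\Big(1+\tau\dv_SX+\frac\tau2|X|^2-\frac{|u|^2}{2\tau}\Big)d\|S\|\\
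&+\int_{\Omega_s}\Big(\frac{b\cdot\nabla^S\psi}\lambda+C\delta+C\frac{|u|^2+\tau^2}{\lambda^2}\Big)d\|S\|+\M\langle W,\phi,s\rangle+C\delta\cE.
\end{align*}

{\it Step 3: integration over the levels.} We integrate over $s\in(-\lambda,L).$ Each point belongs to $\Omega_s$ for an interval of values of $s$ of length exactly $\lambda.$ Using $\lambda\delta=\tau\sqrt\delta,$ $\tau/\lambda=\sqrt\delta,$ \eqref{ubounds} and $\M(W)\le\delta\cE,$ we get
$$
\|T\|(\phi+\lambda)\le\int(\psi+\lambda)\Big(1+\tau\dv_SX+\frac\tau2|X|^2-\frac{|u|^2}{2\tau}\Big)d\|S\|+\int b\cdot\nabla^S\psi\,d\|S\|+C\sqrt\delta\,\cE.
$$
Here $\lambda(\M(S)-\M(T))\le\sqrt\delta\,\cE.$ By Proposition \ref{prop:structure} (b),
\begin{gather*}
\psi\le\phi+\nabla\phi\cdot u+C|u|^2,\qquad|u\cdot\nabla^S\psi|\le C\delta|u|,\\
|\psi+\lambda-\phi|+|\nabla^S\psi-\nabla^S\phi|\le C\sqrt\delta.
\end{gather*}
Hence, again by \eqref{ubounds},
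$$
\|T\|(\phi)-\|S\|(\phi)\le\int\Big(\nabla\phi\cdot u-\frac{\phi|u|^2}{2\tau}+\tau\dv_S(\phi X)+\frac\tau2\phi|X|^2\Big)d\|S\|+C\sqrt\delta\,\cE.
$$
Finally, we use $-\frac{|u|^2}{2\tau}\le-u\cdot X+\frac\tau2|X|^2$ and apply \eqref{law} to the field $\nabla\phi-\phi X.$ This gives \eqref{onestep} with $o(1)=C\sqrt\delta.$
\end{proof}

\begin{corollary}\label{cor:summed}
Let $T_0$ be admissible, and let $\phi\ge0$ and $X$ be smooth on $\R^n\times[0,t^*].$ Then, for $0\le t_1\le t_2\le t^*,$
\begin{equation}\label{summed}
\mu_t^\tau(\phi(\cdot,t))\Big|_{t=t_1}^{t=t_2}\le\int_{t_1}^{t_2}\!\!\int\Big(\p_t\phi+\dv_{T_{\intpart{t/\tau}}}(2\phi X-\nabla\phi)+\phi|X|^2\Big)d\mu_t^\tau\,dt+o(1)
\end{equation}
as $\tau\to0^+,$ uniformly in $t_1,t_2$ and in the choice of the flat flow.
\end{corollary}

\begin{proof}
All cycles lie in $K,$ so we may cut off $\phi$ and $X$ outside a neighborhood of $K.$ For $\intpart{t_1/\tau}<k\le\intpart{t_2/\tau}$ and $k\ge2,$ apply \eqref{onestep} to the $k$-th step with $\phi(\cdot,k\tau)$ and $X(\cdot,k\tau).$ If $k=1$ occurs, use instead \eqref{rough} and $\M(Q_1)=o(1).$ Add $\|T_{k-1}\|(\phi(\cdot,k\tau)-\phi(\cdot,(k-1)\tau))$ to both sides and sum over $k.$ The left-hand side telescopes, and the errors add up to $o(1)$ by \eqref{sums}. Shifting the index in the terms containing $T_{k-1}$ and replacing sums by time integrals costs $O(\tau),$ since the masses are bounded and $\phi,X$ are smooth.
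\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:trapping}]
Let $g$ define the barrier. By \eqref{barrier} and compactness, there are $a,M>0$ such that $g(\cdot,0)<-2a$ on $\spt T_0$ and
$$
\p_tg-\tr_P\nabla^2g\le M|P\nabla g|^2\quad\text{on $(K\times[0,t^*])\cap\{|g|\le2a\}$}
$$
for \emph{all} $m$-planes $P.$ Here $P\nabla g$ is the projection of $\nabla g$ onto $P.$ Let $F(s):=0$ for $s\le-2a,$ and $F(s):=\int_{-2a}^se^{Mr-1/(r+2a)}dr$ otherwise. Then $F$ is smooth and $F''\ge MF'\ge0.$ On $K\times[0,t^*]$ the quantity
$$
(\p_t-\tr_P\nabla^2)F(g)=F'(g)(\p_tg-\tr_P\nabla^2g)-F''(g)|P\nabla g|^2
$$
is bounded, and it is nonpositive where $g\le2a.$ Where $g>2a$ we have $F(g)\ge F(2a)>0.$ Hence, for large $M',$ the function $\phi:=e^{-M't}F(g)$ satisfies $\p_t\phi-\tr_P\nabla^2\phi\le0$ on $K\times[0,t^*]$ for all $P.$ Since $\|T_0\|(\phi(\cdot,0))=0,$ \eqref{summed} with $X=0$ yields
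\begin{equation}\label{smallmass}
\sup_{t\in[0,t^*]}\mu_t^\tau(\{g(\cdot,t)\ge-a\})\to0\quad\text{as $\tau\to0^+,$}
\end{equation}
uniformly in the choice of the flat flow.

Fix $r>0$ such that $|g(x,t)-g(y,s)|\le a$ whenever $x\in K,$ $|x-y|\le r$ and $|t-s|\le2r^2.$ Let $\bar k\tau\le t^*$ and $p\in K\setminus G(\bar k\tau).$ Then $B_r(p)\subset\{g(\cdot,k\tau)\ge-a\}$ for all $k\ge0$ with $0\le(\bar k-k)\tau\le2r^2.$ In particular, $B_r(p)\cap\spt T_0=\emptyset$ if $\bar k\tau<2r^2.$ By \eqref{smallmass}, Theorem \ref{teo:balls} applies once $\tau$ is small, independently of $p$ and $\bar k.$ Thus $p\notin\spt T_{\bar k}.$
\end{proof}

\section{Proof of Theorem \ref{teo:brakke}}\label{sec:brakke}

We pass to the limit in \eqref{summed}, following the compactness argument of \cite[Section 7]{Ilmanen} and the optimization in $X$ of \cite{DGS}. Write $\mu_t^j:=\mu_t^{\tau_j},$ and let $V_t^j$ be the corresponding varifolds.
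\smallskip

{\it Step 1: convergence of the measures.} For $0\le\phi\in C^\infty(\R^n),$ \eqref{summed} with $X=0$ gives
$$
\mu_{t_2}^j(\phi)-C_\phi t_2\le\mu_{t_1}^j(\phi)-C_\phi t_1+o(1),\qquad t_1\le t_2.
$$
Choose a subsequence along which $\mu_t^j$ converges for all rational $t.$ On the rationals, the limit of $\mu_t^j(\phi)-C_\phi t$ is nonincreasing. By the displayed inequality, $\mu_t^j(\phi)$ converges at every $t$ where this monotone function has no jump. Using a countable dense family of functions $\phi,$ and extracting again for the countably many remaining times, we obtain $\mu_t^j\rightharpoonup\mu_t$ for all $t\ge0.$ Clearly $\mu_0=\|T_0\|,$ and $\mu_t\ge\|T(t)\|$ by (F1).
\smallskip

{\it Step 2: convergence of the varifolds.} Let $e_j(t):=\int|H_{V_t^j}|^2d\mu_t^j$ for $t\ge\tau_j,$ and $e_j(t):=+\infty$ for $t<\tau_j.$ By Theorem \ref{teo:minimizers} (d) and \eqref{sums}, $\int_{\tau_j}^\infty e_j\,dt\le2\M(T_0).$ By Fatou's lemma, $\liminf_je_j(t)<+\infty$ for a.e. $t.$ For such $t,$ (V2) provides an integral varifold $V_t$ with weight $\mu_t,$ odd multiplicity part $T(t),$ and $\int|H_{V_t}|^2d\mu_t\le\liminf_je_j(t).$ This proves (a). The functional $X\mapsto\iint\dv_{V_t}X\,d\mu_tdt$ is then bounded in $L^2(d\mu_tdt),$ so $H$ has a representative in this space.

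An integral varifold is determined by its weight. Hence $V_t^j\to V_t$ along \emph{every} subsequence on which $e_j(t)$ is bounded. Let $f=f(x,P,t)$ be continuous and $M>0.$ By dominated convergence, the integral of $|V_t^j(f)-V_t(f)|$ over $\{t\le t^*:e_j(t)\le M\}$ tends to $0.$ The remaining times have measure at most $\tau_j+2\M(T_0)/M.$ Since $M$ is arbitrary,
$$
\int_0^{t^*}|V_t^j(f)-V_t(f)|\,dt\to0\quad\text{for every $t^*>0.$}
$$

{\it Step 3: Brakke's inequality.} Letting $j\to+\infty$ in \eqref{summed} we get
\begin{equation}\label{limit}
\mu_t(\phi(\cdot,t))\Big|_{t=t_1}^{t=t_2}\le\int_{t_1}^{t_2}\!\!\int\Big(\p_t\phi+\dv_{V_t}(2\phi X-\nabla\phi)+\phi|X|^2\Big)d\mu_t\,dt
\end{equation}
for all smooth $\phi\ge0$ and $X.$ The right-hand side equals
$$
\int_{t_1}^{t_2}\!\!\int\big(\p_t\phi+\nabla\phi\cdot H-\phi|H|^2+\phi|X-H|^2\big)\,d\mu_t\,dt.
$$
Letting $X\to H$ in $L^2(d\mu_tdt)$ we obtain \eqref{brakke} for smooth $\phi,$ and then for $\phi\in C_c^1$ by approximation. \qed

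\section{Proof of Theorem \ref{teo:consistency}}\label{sec:consistency}

Fix $t^*\in(0,t^\dag),$ and let $G_s,$ $s\in(0,s_0),$ be the barriers of Lemma \ref{lem:tubes}. By Theorem \ref{teo:trapping} there is $\tau_0(s)>0$ such that all flat flows starting from $\Gamma(0)$ satisfy
\begin{equation}\label{trapped}
\spt T(\tau,k)\subset\{\dist(\cdot,\Gamma(k\tau))<se^{\lambda k\tau}\},\qquad\tau<\tau_0(s),\quad0\le k\tau\le t^*.
\end{equation}
Let $T(\cdot)\in GMM(\cF,T_0)$ be the limit of $T(\tau_j,\cdot),$ and let $\mu_t$ be given by Theorem \ref{teo:brakke}. Letting first $j\to+\infty$ and then $s\to0^+$ in \eqref{trapped}, we find
$$
\spt T(t)\subset\spt\mu_t\subset\Gamma(t),\qquad t\in[0,t^*].
$$

Let $\Gamma^1(t),\dots,\Gamma^N(t)$ be the connected components of $\Gamma(t),$ labelled continuously in $t.$ By (F5), for each $t$ there is a unique $I\subset\{1,\dots,N\}$ with $T(t)=\sum_{i\in I}\Gamma^i(t).$ For fixed $I,$ both sides are continuous in $t$ in the flat norm, by Theorem \ref{teo:existence} and the smoothness of $\Gamma(\cdot).$ So the times corresponding to the different sets $I$ form a finite partition of $[0,t^*]$ into closed sets. Since $[0,t^*]$ is connected and $T(0)=\Gamma(0),$ we conclude that $T(t)=\Gamma(t)$ on $[0,t^*].$ As $t^*$ is arbitrary, the first assertion is proved.

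By Theorem \ref{teo:existence} it follows that, for any choice of flat flows, $T(\tau,\intpart{t/\tau})\to\Gamma(t)$ in the flat norm uniformly on $[0,t^*].$ Suppose that (a) fails on $[0,t^*].$ In view of \eqref{trapped}, there are then $r>0,$ $\tau_j\to0^+,$ $t_j\to t$ and $x_j\in\Gamma(t_j)$ with $x_j\to x\in\Gamma(t),$ such that $B_r(x_j)$ does not meet $\spt T(\tau_j,\intpart{t_j/\tau_j}).$ By (F1), $\cH^m(\Gamma(t)\cap B_{r/2}(x))=0,$ a contradiction.

It remains to prove (b). Every sequence of flat flows with $\tau_j\to0^+$ has a subsequence as in Theorem \ref{teo:brakke}, so it is enough to identify $\mu_t.$ We know that $\mu_t\ge\cH^m\res\Gamma(t).$ Since $\spt\mu_t\subset\Gamma(t),$ for a.e. $t$ the tangent planes of $V_t$ are those of $\Gamma(t).$ Let $X$ be a smooth extension of $H_{\Gamma(t)}$ to $\R^n\times[0,t^*],$ so that $\dv_{\Gamma(t)}X=-|H_{\Gamma(t)}|^2$ on $\Gamma(t).$ Then \eqref{limit} with $\phi=1$ gives
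\begin{align*}
\mu_t(\R^n)&\le\cH^m(\Gamma(0))-\int_0^t\!\!\int|H_{\Gamma(s)}|^2\,d\mu_s\,ds\\
&\le\cH^m(\Gamma(0))-\int_0^t\!\!\int_{\Gamma(s)}|H_{\Gamma(s)}|^2\,d\cH^m\,ds=\cH^m(\Gamma(t)).
\end{align*}
Hence $\mu_t=\cH^m\res\Gamma(t)$ for all $t\in[0,t^*].$ \qed

\end{document}
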